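\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\E}{\mathbb{E}}

\title{On the number of $1$-perfect codes\\ and the size of their bitrades}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the number of clique designs in a graph using only the neighborhood of a vertex in a bitrade. As an application, we prove that the number $N(n)$ of binary $1$-perfect codes of length $n=2^r-1$ satisfies $\log_2\log_2N(n)=n/2+O(\log n)$. This matches Vasil'ev's construction of 1962; the earlier upper bound was $n-O(\log n)$. Over any fixed alphabet of size $q$, we show that there are at most $\exp(O(nq^{n/2}))$ $1$-perfect codes of length $n$. We also prove that the minimum cardinality of a $1$-perfect bitrade in the Hamming graph $H(qr+1,q)$ is $2(q!)^r$ for all $q$ and $r$.
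\end{abstract}

\section{Introduction}

This paper answers two questions about $1$-perfect codes. We find the asymptotics of the double logarithm of the number of binary codes, and we find the minimum cardinality of a $1$-perfect bitrade over an arbitrary alphabet. All logarithms are to the base $2$.

We start with the binary case, which shows the main idea. A set $C$ of binary words of length $n$ is a \emph{$1$-perfect code} if every word is within Hamming distance $1$ of exactly one word of $C$. Such codes exist if and only if $n=2^r-1$. Let $N(n)$ be their number. In 1962, Vasil'ev \cite{Vas} proved that
$$\log N(n)\ge \frac{2^{(n+1)/2}}{n+1}.$$
Later constructions, of which the best is in \cite{KA}, improve only lower-order terms of this estimate. In the other direction, Avgustinovich \cite{Avg} showed that a code is determined by its words in a middle layer of the cube, which gives
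$$\log\log N(n)\le n-\tfrac32\log n+\log\log n+O(1).$$
To our knowledge, no upper bound of the form $(1-\varepsilon)n$ has been obtained, and even the asymptotics of $\log\log N(n)$ has remained open; see \cite{Heden,KA} for the history. We prove that
\begin{equation}\label{eq:main}
\frac{2^{(n+1)/2}}{n+1}\ \le\ \log N(n)\ \le\ \frac{n+4}{4}\cdot 2^{(n+1)/2}.
\end{equation}
Thus $\log\log N(n)=n/2+O(\log n)$.

The proof is stated in the language of clique bitrades of Krotov, Mogilnykh, and Potapov \cite{KMP}. They view the difference of two designs as a regular bipartite subgraph of a distance-regular graph. Its order is at least a number $W$, the weight-distribution bound, and equality holds exactly when the subgraph is isometric. For binary $1$-perfect codes, taken in their extended form, the extremal subgraph is the cube of dimension $(n+1)/2$, and $W=2^{(n+1)/2}$. Disjoint minimum bitrades can be switched independently, which explains the lower bound in \eqref{eq:main}.

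To get an upper bound, we fix a code $C$ and a word $z\notin C$. The neighbors of $z$ are the same in all bitrades that bring $z$ into $C$: they are the codewords at distance at most $2$ from $z$. Now order the words lexicographically, after a random translation. Then $z$ precedes all these neighbors with probability $1/W$, whether or not they extend to a minimum bitrade. So, on average, at most $2^n/W$ words $z$ have this property, and we show that these words determine $C$.

Several ingredients are borrowed. Revealing an object in a random order to estimate its entropy is the method of Radhakrishnan \cite{Rad}, applied to designs by Linial and Luria \cite{LL}. Describing an object by a few corrections to a deterministic algorithm goes back at least to Kleitman and Winston \cite{KW}. The greedy lexicographic algorithm is a classical way to build codes \cite{CS}. The choice of the order is essential here: a uniformly random order of the words would give the probability $2/(n+3)$ in place of $1/W$.

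The second question concerns the Hamming graph $H(n,q)$, where $1$-perfect bitrades can exist only if $n=qr+1$ \cite{VK}. Mogilnykh and Solov'eva \cite{MS} constructed bitrades of cardinality $2(q!)^r$. This value was known to be the minimum for $q=2$ \cite{EV}, for $q=3$ \cite{Val}, for $q=4$ \cite{VV,MS}, and for $r=1$ \cite{MS}. The general problem is discussed in \cite{Val}. We show that the construction is optimal in all cases.

In Section~\ref{s:general}, we prove a reconstruction criterion (Theorem~\ref{t:rec}) and a counting bound (Theorem~\ref{t:count}) for arbitrary clique designs. Section~\ref{s:ex} gives two examples in which the parameter of this bound equals the weight-distribution bound. In Section~\ref{s:number}, we count $1$-perfect codes (Theorems~\ref{t:q} and~\ref{t:bin}). In Section~\ref{s:min}, we find the minimum cardinality of a $1$-perfect bitrade (Theorem~\ref{t:min}).

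\section{General theory}\label{s:general}

\subsection{Basic definitions}

Let $\Gamma$ be a finite graph with vertex set $V$, and let $S$ be a family of cliques of $\Gamma$ that covers all vertices and all edges. A set $C\subseteq V$ is a \emph{design} if $|C\cap K|=1$ for all $K\in S$. In particular, a design is an independent set. A \emph{bitrade} is a pair $(T_0,T_1)$ of disjoint nonempty subsets of $V$ such that
$$|T_0\cap K|=|T_1\cap K|\le1\qquad\text{for all }K\in S.$$
Its \emph{cardinality} is $|T_0\cup T_1|$. If $C$ and $C'$ are different designs, then $(C\setminus C',C'\setminus C)$ is a bitrade. These are the clique designs and clique bitrades of \cite{KMP}, except that we impose no regularity on $\Gamma$ and $S$.

For a design $C$ and a vertex $z\notin C$, let $R_C(z)$ be the set of neighbors of $z$ in $C$. Given a linear order $\prec$ on $V$, we call $z\notin C$ \emph{exceptional} for $C$ if $z\prec x$ for all $x\in R_C(z)$. The set of exceptional vertices is denoted by $F_\prec(C)$.

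We write $\Ent$ for the Shannon entropy and use only its chain rule and subadditivity. The function $h(p)=-p\log p-(1-p)\log(1-p)$ is concave, increases on $[0,1/2]$, and satisfies $h(p)\le p\log(e/p)$.

\subsection{A reconstruction criterion}

\begin{theorem}\label{t:rec}
Let $\prec$ be a linear order on $V$, and let $C$ and $C'$ be different designs. Then the first vertex of $C\mathbin{\triangle}C'$ is exceptional for the design that does not contain it. Consequently, $F_\prec(C)\ne F_\prec(C')$.
\end{theorem}

\begin{proof}
Let $z$ be the first vertex of $C\mathbin{\triangle}C'$. By symmetry, we may assume that $z\in C'\setminus C$. Since $C'$ is independent, no vertex of $R_C(z)$ belongs to $C'$. Hence $R_C(z)\subseteq C\mathbin{\triangle}C'$, and $z$ precedes all vertices of $R_C(z)$. So $z\in F_\prec(C)$. On the other hand, $z\notin F_\prec(C')$ because $z\in C'$.
\end{proof}

\begin{remark}
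The reconstruction is explicit. Go through $V$ in the order $\prec$, and select a vertex unless it belongs to $F_\prec(C)$ or is adjacent to a vertex selected earlier. By induction, the selected vertices are exactly those of $C$.
\end{remark}

\subsection{The counting bound}

Let $\Lambda\ge2$ be a real number. We say that a random linear order $\prec$ on $V$ is \emph{$\Lambda$-sparse} if
$$\Pr\bigl(z\in F_\prec(C)\bigr)\le 1/\Lambda$$
for every design $C$ and every vertex $z\notin C$. This condition involves only the vertex $z$ and its neighbors.

\begin{theorem}\label{t:count}
Suppose that there is a $\Lambda$-sparse random order on $V$. If the number $N$ of designs is positive, then
$$\log N\le |V|\,h(1/\Lambda)\le\frac{|V|}{\Lambda}\log(e\Lambda).$$
\end{theorem}

\begin{proof}
Choose a design $C$ uniformly at random, independently of the order. The expectation of $|F_\prec(C)|$ is at most $|V|/\Lambda$. Hence we can fix one order $\prec$ for which the expectation over $C$ alone is at most $|V|/\Lambda$.

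For this order, put $p_z=\Pr(z\in F_\prec(C))$. The average of the numbers $p_z$, $z\in V$, is at most $1/\Lambda\le1/2$. By Theorem~\ref{t:rec}, the random set $F_\prec(C)$ takes $N$ values with equal probabilities. Subadditivity of the entropy and the properties of $h$ now give
$$\log N=\Ent\bigl(F_\prec(C)\bigr)\le\sum_{z\in V}h(p_z)\le|V|\,h(1/\Lambda).\qedhere$$
\end{proof}

The size of bitrades limits how large $\Lambda$ can be.

\begin{proposition}\label{p:limit}
If there is a $\Lambda$-sparse random order, then $|C\mathbin{\triangle}C'|\ge\Lambda$ for any two different designs $C$ and $C'$.
\end{proposition}

\begin{proof}
By Theorem~\ref{t:rec}, in every order some vertex of $C\mathbin{\triangle}C'$ is exceptional for the design that does not contain it. For each vertex, this happens with probability at most $1/\Lambda$.
\end{proof}

\section{Two examples}\label{s:ex}

In both examples below, $\Gamma$ is distance-regular, and we reach $\Lambda=W$, where $W$ is the weight-distribution bound. For these graphs, $W$ is the minimum cardinality of a bitrade; see \cite[Section~3]{KMP}.

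\begin{example}\label{x:halved}
Let $n$ be even, and let $\Gamma$ be the halved $n$-cube on the binary words of even weight. Each word of odd weight defines a clique of $S$, formed by the words at Hamming distance $1$ from it. The designs are the extended $1$-perfect codes, and $W=2^{n/2}$.

Let $e_1,\ldots,e_n$ be the words of weight $1$, and let $z\in V\setminus C$. For every $j$, there is exactly one $k\ne j$ such that $z+e_j+e_k\in C$. So $R_C(z)$ corresponds to a perfect matching of the coordinates. Choose a binary word $t$ uniformly at random, and let $x\prec y$ if $x+t$ is lexicographically smaller than $y+t$. For $j<k$, we have $z\prec z+e_j+e_k$ if and only if $z_j=t_j$. Thus $z$ is exceptional if and only if $n/2$ specified bits of $t$ take specified values, and the order is $2^{n/2}$-sparse.
\end{example}

\begin{example}
Let $\Gamma$ be the Johnson graph $J(v,w)$, $v\ge2w$. Each $(w-1)$-set defines a clique of $S$, formed by the $w$-sets that contain it. The designs are the Steiner systems $\mathrm S(w-1,w,v)$, and $W=2^w$.

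If a $w$-set $z$ is not a block, then $R_C(z)$ consists of $w$ blocks $(z\setminus\{a\})\cup\{b(a)\}$, $a\in z$. The points $b(a)$ are distinct, since two blocks cannot share $w-1$ points. Order the points uniformly at random, and let $x\prec y$ if the first point of $x\mathbin{\triangle}y$ lies in $x$. Then $z$ is exceptional if and only if $a$ precedes $b(a)$ for all $a\in z$, which has probability $2^{-w}$. So the logarithm of the number of systems is at most $\binom vw h(2^{-w})$. This improves the bound $\binom vw h(1/(v-w+1))$, given by the number of blocks alone, whenever $2^w>v-w+1$.
\end{example}

\section{The number of $1$-perfect codes}\label{s:number}

Let $\Sigma=\{0,\ldots,q-1\}$, where $q\ge2$ need not be a prime power. From now on, $V=\Sigma^n$, the family $S$ consists of the Hamming balls of radius $1$, and two different words are adjacent in $\Gamma$ if their Hamming distance $d$ is at most $2$. The designs are the \emph{$q$-ary $1$-perfect codes}, and the bitrades are the \emph{$1$-perfect bitrades} in $H(n,q)$. We denote the number of codes by $N_q(n)$, so that $N(n)=N_2(n)$.

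The following lemma describes the neighborhood of a vertex, both for codes and for bitrades.

\begin{lemma}\label{l:local}
Let $D\subseteq\Sigma^n$ be a set in which different words are at distance at least $3$. Let $z\notin D$, and suppose that every ball of radius $1$ containing $z$ meets $D$. Put $R=\{x\in D: d(x,z)\le2\}$. Then the following hold.

{\rm(i)} Exactly one word of $R$ is at distance $1$ from $z$. If it differs from $z$ in the coordinate $i_0$, then all other words of $R$ agree with $z$ in this coordinate.

{\rm(ii)} For every $i\ne i_0$ and every symbol $a\ne z_i$, exactly one word $x\in R$ has $x_i=a$.

{\rm(iii)} The pairs of coordinates in which the other words of $R$ differ from $z$ are distinct. They are the edges of a $(q-1)$-regular graph $G$ on the $n-1$ coordinates different from $i_0$.
\end{lemma}

\begin{proof}
The ball centered at $z$ contains a word $x^0\in D$, and $d(x^0,z)=1$. Any other word $x\in R$ satisfies $d(x,x^0)\ge3$. This is possible only if $d(x,z)=2$ and $x_{i_0}=z_{i_0}$. So (i) holds.

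Let $u$ be obtained from $z$ by writing $a$ in the coordinate $i\ne i_0$. The ball centered at $u$ contains exactly one word of $D$. This word belongs to $R$, and it is not $x^0$ because $d(u,x^0)=2$. A word $x$ with $d(x,z)=2$ lies in this ball if and only if $x_i=a$. This proves (ii).

Two words that differ from $z$ in the same two coordinates are within distance $2$ of each other. So the pairs in (iii) are distinct. By (ii), every $i\ne i_0$ belongs to exactly $q-1$ of them.
\end{proof}

\begin{theorem}\label{t:q}
For all $q\ge2$ and $n\ge1$ such that $N_q(n)>0$,
$$\log N_q(n)\le\tfrac12\,q^{(n+1)/2}\,\log\bigl(2e\,q^{(n-1)/2}\bigr).$$
\end{theorem}

\begin{proof}
Choose linear orders $<_1,\ldots,<_n$ on $\Sigma$ uniformly and independently. For different words $x$ and $y$, let $x\prec y$ if $x_i<_iy_i$, where $i$ is the smallest coordinate in which they differ. We show that this order is $2q^{(n-1)/2}$-sparse.

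Fix a code $C$ and a word $z\notin C$, and apply Lemma~\ref{l:local} with $D=C$. Then $R=R_C(z)$. For $i\ne i_0$, let $d_i$ be the number of neighbors $j>i$ of $i$ in the graph $G$. Exactly $d_i$ words of $R$ first differ from $z$ in the coordinate $i$. By Lemma~\ref{l:local}(ii), they have distinct symbols there. So $z$ precedes all of them with probability $1/(1+d_i)$, and this event depends only on $<_i$. Similarly, $z$ precedes the word of $R$ at distance $1$ with probability $1/2$, and this event depends only on $<_{i_0}$. By independence,
\begin{equation}\label{eq:prob}
\Pr\bigl(z\in F_\prec(C)\bigr)=\frac12\prod_{i\ne i_0}\frac1{1+d_i}.
\end{equation}

The convex function $s\mapsto q^{s/(q-1)}$ agrees with $1+s$ at $s=0$ and at $s=q-1$. Since $0\le d_i\le q-1$, we get $1+d_i\ge q^{d_i/(q-1)}$. The sum of the numbers $d_i$ is the number of edges of $G$, that is, $(n-1)(q-1)/2$. Hence the probability \eqref{eq:prob} is at most $\frac12q^{-(n-1)/2}$. It remains to apply Theorem~\ref{t:count} with $|V|=q^n$ and $\Lambda=2q^{(n-1)/2}$.
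\end{proof}

\begin{theorem}\label{t:bin}
For every $n=2^r-1\ge3$, the number of binary $1$-perfect codes of length $n$ satisfies \eqref{eq:main}. In particular,
$$\Bigl|\log\log N(n)-\frac{n+1}2\Bigr|\le\log(n+1).$$
\end{theorem}

\begin{proof}
For $q=2$, Theorem~\ref{t:q} gives
$$\log N(n)\le2^{(n-1)/2}\Bigl(\frac{n+1}2+\log e\Bigr)\le\frac{n+4}4\cdot2^{(n+1)/2}.$$

The lower bound is Vasil'ev's \cite{Vas}, and we recall his construction. Let $D$ be a binary $1$-perfect code of length $m=(n-1)/2$. For every function $\lambda:D\to\{0,1\}$, the set
$$\bigl\{(u,\ u+c,\ u_1+\dots+u_m+\lambda(c)) : u\in\{0,1\}^m,\ c\in D\bigr\},$$
with addition modulo $2$, is a $1$-perfect code of length $n$. The words with $u=0$ determine $\lambda$. So $\log N(n)\ge|D|=2^m/(m+1)=2^{(n+1)/2}/(n+1)$.

The last claim follows from \eqref{eq:main} because $(n+4)/4\le n+1$.
\end{proof}

\begin{corollary}
Let $n=2^r-1\to\infty$. Let $M(n)$ be either the number of inequivalent binary $1$-perfect codes of length $n$ or the number of partitions of $\{0,1\}^n$ into $1$-perfect codes. Then $\log\log M(n)=n/2+O(\log n)$.
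\end{corollary}

\begin{proof}
An equivalence class contains at most $2^nn!$ codes, so in the first case $N(n)/(2^nn!)\le M(n)\le N(n)$. A partition consists of $n+1$ codes, and every code $C$ occurs in the partition $\{C,C+e_1,\ldots,C+e_n\}$. So in the second case $N(n)/(n+1)\le M(n)\le N(n)^{n+1}$. In both cases, the claim follows from \eqref{eq:main}.
\end{proof}

\section{Minimum $q$-ary $1$-perfect bitrades}\label{s:min}

In the proof of Theorem~\ref{t:q}, the order of the coordinates was fixed. If it is random, then each factor $1+d_i$ in \eqref{eq:prob} is uniformly distributed on $\{1,\ldots,q\}$. This leads to an exact bound on the cardinality of a bitrade. The averaging over orders is as in \cite{Rad}, but here we need a lower estimate of the entropy.

\begin{theorem}\label{t:min}
Every $1$-perfect bitrade in $H(n,q)$ has cardinality at least $2(q!)^{(n-1)/q}$. For all $q\ge2$ and $r\ge1$, the minimum cardinality of a $1$-perfect bitrade in $H(qr+1,q)$ is $2(q!)^r$.
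\end{theorem}

\begin{proof}
Let $(T_0,T_1)$ be a bitrade, and put $T=T_0\cup T_1$. Call two words of $T$ \emph{partners} if they belong to different parts and are within distance $2$ of each other. Lemma~\ref{l:local} applies to every $z\in T$, with $D$ being the part that does not contain $z$. It provides a coordinate $i_0(z)$ and a graph $G(z)$. It also shows the following.
\begin{quote}
$(*)$ For every $z\in T$, every coordinate $i$, and every symbol $a\ne z_i$, at most one partner of $z$ has $a$ in the coordinate $i$.
\end{quote}

For a set $I$ of coordinates and a coordinate $i\notin I$, let $m(z,i,I)-1$ be the number of partners of $z$ that agree with $z$ on $I$ and differ from $z$ in the coordinate $i$. Let $X$ be a uniformly random word of $T$, and let $X_I$ be its restriction to $I$. We claim that
\begin{equation}\label{eq:ent}
\Ent(X_i\mid X_I)\ge\E\log m(X,i,I).
\end{equation}

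Let $U$ be the set of words of $T$ with a given restriction to $I$. Put $U_a=\{z\in U:z_i=a\}$, and suppose that $U_a\ne\emptyset$. By $(*)$, every word of $U\setminus U_a$ has at most one partner in $U_a$. Counting the pairs of partners between $U_a$ and $U\setminus U_a$ in two ways, we obtain
$$\sum_{z\in U_a}\bigl(m(z,i,I)-1\bigr)\le|U|-|U_a|.$$
So the average of $m(z,i,I)$ over $U_a$ is at most $|U|/|U_a|$. By concavity, the average of $\log m(z,i,I)$ over $U_a$ is at most $\log(|U|/|U_a|)$. Multiplying by $|U_a|/|T|$ and summing over all $U$ and $a$ gives \eqref{eq:ent}.

Now fix an ordering of the coordinates, and let $I_i$ be the set of coordinates that come before $i$. The chain rule and \eqref{eq:ent} give
\begin{equation}\label{eq:chain}
\log|T|=\sum_{i=1}^n\Ent(X_i\mid X_{I_i})\ge\frac1{|T|}\sum_{z\in T}\sum_{i=1}^n\log m(z,i,I_i).
\end{equation}
We average \eqref{eq:chain} over all $n!$ orderings. Fix $z\in T$. If $i=i_0(z)$, then $m(z,i,I_i)=2$ for every ordering. Otherwise, $m(z,i,I_i)-1$ is the number of neighbors of $i$ in $G(z)$ that come after $i$. Since $i$ has $q-1$ neighbors, $m(z,i,I_i)$ is uniformly distributed on $\{1,\ldots,q\}$, and the average of its logarithm is $\frac1q\log q!$. Therefore,
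$$\log|T|\ge1+\frac{n-1}q\log q!,$$
which is the required lower bound.

For $n=qr+1$, the bound is attained by the construction of \cite{MS}, which we recall for completeness. Let $T$ consist of all words $(p_1,\ldots,p_r,\varepsilon)$, where each $p_j\in\Sigma^q$ is a permutation of $\Sigma$ and $\varepsilon\in\{0,1\}$. Then $|T|=2(q!)^r$. Split $T$ into two parts according to the sign $(-1)^\varepsilon\prod_j\operatorname{sgn}p_j$. The ball centered at a word $(u_1,\ldots,u_r,\delta)$, where $u_j\in\Sigma^q$ and $\delta\in\Sigma$, meets $T$ only in the following two cases.

In the first case, all $u_j$ are permutations. Then the ball contains exactly two words of $T$, namely $(u_1,\ldots,u_r,0)$ and $(u_1,\ldots,u_r,1)$.

In the second case, $\delta\in\{0,1\}$, one block $u_j$ has exactly $q-1$ distinct symbols, and the other blocks are permutations. Then the ball again contains exactly two words of $T$. They are obtained by writing the missing symbol in one of the two positions of the repeated symbol, so they differ by a transposition.

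In both cases the two words have opposite signs. Hence the two parts form a bitrade.
\end{proof}

\begin{corollary}
Any two different $q$-ary $1$-perfect codes $C$ and $C'$ of length $n$ satisfy $|C\setminus C'|\ge(q!)^{(n-1)/q}$.
\end{corollary}

\begin{proof}
The pair $(C\setminus C',C'\setminus C)$ is a bitrade, and its parts have equal size because $|C|=|C'|$.
\end{proof}

\begin{problem}
Theorem~\ref{t:bin} does not give the asymptotics of $\log N(n)$ itself: the two sides of \eqref{eq:main} differ by a factor of about $n^2/4$. Is the lower bound asymptotically exact? A larger $\Lambda$ cannot help, by Proposition~\ref{p:limit}, since two of Vasil'ev's codes can differ in just $2^{(n+1)/2}$ words.
\end{problem}

\begin{problem}
For $q\ge3$, Theorem~\ref{t:q} is not matched by known constructions, and the asymptotics of $\log\log N_q(n)$ remains open. If the graph $G$ is a disjoint union of cliques of order $q$, then the probability \eqref{eq:prob} is exactly the reciprocal of the bound in Theorem~\ref{t:min}. Is it true that
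$$\log N_q(n)\le q^{n+o(n)}/(q!)^{n/q}$$
for every fixed $q$?
\end{problem}

\end{document}
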